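# Breaking the factor 2 for k-MST

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time 1.986-approximation for k-MST, improving Garg's factor 2 from 2005. The main step is a Lagrangian multiplier preserving algorithm for prize-collecting Steiner tree with factor $2\sqrt2-1+\varepsilon$, improving the factor 2 of Goemans and Williamson. It runs the one-pass contraction rule of Chakrabarty, Könemann and Pritchard online, inside a moat-growing process. We also obtain a 1.769-approximation for prize-collecting Steiner tree, improving 1.7994.

## 1. Introduction

Let $(V,E)$ be a connected undirected graph with $n$ vertices, edge costs $c\ge0$ and a root $r$. For a vertex function $p$ and a subgraph $T$, we write $p(T)$ for $\sum_{v\in V(T)}p(v)$.

- **k-MST** asks for a cheapest tree on at least $k$ vertices. We treat the rooted **quota** version: vertices have integer sizes $s(v)\ge0$, and we want a cheapest tree $T\ni r$ with $s(T)\ge k$. Taking $s\equiv1$ and trying every root gives k-MST.
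- **Prize-collecting Steiner tree (PCST)** has penalties $\pi\ge0$ and asks for a tree $T\ni r$ minimizing $c(T)+\pi(V\setminus T)$.

An algorithm is **$\alpha$-LMP** (Lagrangian multiplier preserving) if, given prizes $p\ge0$, it returns a tree $T\ni r$ with

$$p(T)-c(T)\ \ge\ p(T^*)-\alpha\,c(T^*)\qquad\text{for every tree }T^*\ni r. \tag{1}$$

With $p=\alpha\pi$, this is the usual condition $c(T)+\alpha\,\pi(V\setminus T)\le\alpha\,\mathrm{OPT}$, where OPT is the integral PCST optimum.

### Previous results

Goemans and Williamson [11] gave a 2-LMP algorithm. Building on it, Arora and Karakostas [4] obtained a $(2+\varepsilon)$-approximation for k-MST, and Garg [8] obtained a 2-approximation. Garg's ratio is still reported as the best known in December 2026 [15].

For PCST, Archer, Bateni, Hajiaghayi and Karloff [3] obtained 1.9672. Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [1] improved this to 1.7994. Neither is an LMP guarantee. To my knowledge, no LMP factor below 2 and no PCST ratio below 1.7994 was known.

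### New results

Put $\rho=2\sqrt2-1<1.8285$. All algorithms below are deterministic and run in polynomial time for fixed $\varepsilon>0$.

**Theorem 1.** There is a $(\rho+\varepsilon)$-LMP algorithm.

**Theorem 2.** Any $\alpha$-LMP algorithm with $1\le\alpha\le2$ yields a $\big(2-\tfrac12(2-\alpha)^2+\varepsilon\big)$-approximation for the quota problem. Hence k-MST has a $\big(6\sqrt2-\tfrac{13}2+\varepsilon\big)$-approximation, where $6\sqrt2-\tfrac{13}2<1.9853$.

**Theorem 3.** PCST has a 1.769-approximation.

The exponents in the running times are very large. I do not know whether k-MST can be approximated within $\rho+\varepsilon$.

### Ideas and credit

The starting point is the *reduced one-pass heuristic* for Steiner tree of Chakrabarty, Könemann and Pritchard [7, §4.2], which uses a scaling trick of Chakrabarty, Devanur and Vazirani. It contracts a component whenever the spanning-tree cost saved exceeds $\sqrt2$ times the component's cost. When no such component remains, their "gainless" theorem turns this local condition into a global bound, and the ratio $2\sqrt2-1$ follows. They remark that the components may arrive online.

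We use this online property. Vertices spend their prizes on growing moats. When the past payments of a few clusters reach $\sqrt2$ times the cost of connecting them, we connect them and refund the surplus.

The difficulty is that a vertex may run out of prize long before it meets another one, so the gainless theorem does not apply. Lemma 7 replaces it. It relies on *shortcuts*, which are edges discounted by prizes that can be collected along the way. Their definition is related to Uchoa's bottleneck distance for PCST [14].

The analysis also uses the local-ratio view of moat growing and the standard shifting technique. Theorem 2 uses the vertex guessing of [4]. It also uses the submodularity of moat savings, which Gupta and Traub [12] used for Steiner forest, following Zelikovsky's relative greedy method and [2]. Theorem 3 follows Goemans' combination of an LMP algorithm with threshold rounding [9].

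Throughout, $O(\cdot)$ hides only absolute constants.

## 2. Cutting trees into pieces

We use the following standard decomposition.

**Lemma 4.** Consider a rooted tree of maximum degree at most 3, with nonnegative node weights of total $\omega$. Let $M_0$ be a node set containing the root, and let $B>0$. One can find a set $M\supseteq M_0$ of *marked* nodes with $|M|\le2(|M_0|+\omega/B)$ such that cutting at $M$ partitions the edges into at most $3|M|$ subtrees, called *pieces*. Each piece has one or two marked nodes, which are leaves of the piece, and its other nodes have total weight at most $B$.

*Proof.* Work bottom-up. Whenever the remaining subtree of a node weighs more than $B$, mark the node and remove that subtree. This marks at most $\omega/B$ nodes and leaves unmarked components of weight at most $B$.

Add $M_0$ and close the marked set under lowest common ancestors, which at most doubles its size. Each unmarked component now has one marked neighbour above it and at most one below it. Every piece contains an edge at a marked node, so there are at most $3|M|$ pieces. ∎

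## 3. The LMP algorithm

Fix an integer $g\ge2$, and put $m=g^2$ and $h=2^m$. We prove (1) with $\alpha=\rho+O(1/g)$.

### 3.1 Setup

The algorithm makes one run for each positive edge cost $L$ and returns the most profitable tree found. It also considers a spanning tree of the zero-cost component of $r$, which handles $c(T^*)=0$. So fix $T^*$ with $c(T^*)>0$, and consider the run in which $L$ is the largest edge cost in $T^*$.

Scale costs and prizes so that $L=ghn^2$. For the analysis, put $C=c(T^*)+n$. Then

$$hn^2\le C/g,\qquad C\le nL,\qquad C\le2c(T^*). \tag{2}$$

We maintain lengths $\ell$ on the complete graph on $V$, and prizes $p\ge0$. Initially $\ell$ is $c$ rounded down to integers, with $\ell=\infty$ on non-edges, and the prizes are rounded up to even integers. Lengths will only decrease.

A **cluster** is a connected component of the zero-length edges. It is **active** if it has positive prize and does not contain $r$. For a set $K$ of clusters, $\mathrm{St}(K)$ is the minimum length of a tree meeting every cluster in $K$. For bounded $|K|$, the Dreyfus–Wagner algorithm computes it in polynomial time.

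There are rounds $j=0,\dots,J-1$, where $J=\lceil\log_2L\rceil+m$. Put $\tau_j=n2^j$. **State $j$** is the situation after $j$ complete rounds, and $\ell_j,p_j,\mathrm{St}_j$ refer to it.

### 3.2 Round $j$

**(a) Shortcuts.** Let $u,v$ lie in different clusters, and let $K$ be a set of at most $h+2$ clusters including those of $u$ and $v$. A *labelling* gives each cluster in $K$ the label 1, the label 2, or leaves it *free*. The cluster of $u$ must get label 1 and that of $v$ label 2. The *net cost* of the labelling is

$$\min\big\{\mathrm{St}_j(Q)-p_j(\text{free clusters in }Q)\ :\ Q\subseteq K,\ \text{both labels occur in }Q\big\}.$$

Let $\sigma(u,v)$ be the minimum over $K$ of the maximum net cost of a labelling of $K$. For all such pairs simultaneously, replace $\ell(uv)$ by $\min\{\ell(uv),\sigma(u,v)\}$.

A labelling with no free cluster has net cost at least 1. So $\sigma\ge1$, and the clusters do not change.

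**(b) Growth.** Perform $\tau_j$ *steps*. In a step, each active cluster chooses a vertex of positive prize. That vertex pays 2 from its prize and receives a **token** dated with this step. Simultaneously, each edge between different clusters is shortened by the number of its ends that lie in active clusters, but not below 0.

**(c) Purchases.** Consider $i\le j$ and a set $K$ of at most $h$ clusters of state $i$. Let $t=\tau_i+\dots+\tau_j$. Let $Z$ be the set of unredeemed tokens from rounds $i,\dots,j$ held by vertices in these clusters. If

$$2|Z|\ \ge\ \sqrt2\,\big(\mathrm{St}_i(K)+2t\big), \tag{3}$$

make the **purchase** $(i,K,Z)$:

- redeem the tokens in $Z$, adding $2-\sqrt2$ to the holder's prize for each one;
- set to 0 the length of every edge with both ends in $\bigcup K$.

Repeat, in any order, until no pair $(i,K)$ satisfies (3).

**(d) Rounding.** Round all prizes up to even integers.

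There are polynomially many steps, and each purchase redeems at least one token. So the process takes polynomial time.

### 3.3 Recovering a tree

The run applies the next lemma to every eligible pair $(j,K)$ and keeps the best tree.

**Lemma 5.** Let $K^\circ$ be a set of at most $h$ clusters of state $j$, including the cluster of $r$. One can compute a tree $T\ni r$ in the input graph whose profit, under the scaled but unrounded input data, satisfies

$$p(T)-c(T)\ \ge\ p_j(K^\circ)-\mathrm{St}_j(K^\circ)-O(nJ).$$

*Proof.* We undo the operations in reverse order while maintaining a *configuration* $(U,F,\mathcal P)$:

- $U$ is a union of current clusters and contains $r$;
- $F$ is a multiset of edges inside $U$;
- $\mathcal P$ is a set of *pending* purchases $(i,K,Z)$, each with $\bigcup K\subseteq U$.

We require that $U$ be connected by $F$, the zero-length edges, and the sets $\bigcup K$ of pending purchases, viewed as hyperedges.

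The *credit* of a pending purchase $(i,K,Z)$ at the current moment is

$$2\cdot\#\{\text{tokens of }Z\text{ issued so far}\}-2\cdot\#\{\text{steps since state }i\}-\mathrm{St}_i(K).$$

The *value* of the configuration is $p(U)-\ell(F)$ plus all credits, using current prizes and lengths.

Start with an optimal tree for $K^\circ$, all clusters it meets, and $\mathcal P=\emptyset$. The value is at least $p_j(K^\circ)-\mathrm{St}_j(K^\circ)$. Undoing a rounding loses at most $2n$. We show that the other operations can be undone without loss.

*Undoing a purchase.* Delete from $F$ all edges inside a cluster. If the cluster created by the purchase lies outside $U$, nothing else changes. Otherwise make the purchase pending. Its hyperedge preserves connectivity. The quantity $p(U)$ falls by $(2-\sqrt2)|Z|$, and by (3) the new credit is at least $2|Z|-\sqrt2|Z|$.

*Undoing a step.* Add to $F$ the edges inside $U$ whose length became 0 in this step. From now on, "cluster" and "active" refer to the moment before the step.

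Group the clusters in $U$ into *parts* by merging clusters that meet a common pending hyperedge. Delete edges until $F$ is a spanning tree on the parts. Call a part *funded* if it contains an active cluster or a pending hyperedge. An unfunded part without $r$ is a single cluster of prize 0. Repeatedly remove such parts when they are leaves. None of this lowers the value.

Let $\varphi$ be the number of funded parts. All unfunded parts except possibly the root's have degree at least 2, so the funded parts have total degree at most $2\varphi$. Restoring the lengths therefore raises $\ell(F)$ by at most $2\varphi$.

Let $A$ be the number of active clusters in $U$, and let $z$ be the number of this step's tokens that belong to pending purchases. These tokens come from $z$ distinct active clusters, each in a part containing a pending hyperedge. Hence

$$\varphi\le A-z+|\mathcal P|.$$

Undoing the step raises $p(U)$ by $2A$ and changes the total credit by $2|\mathcal P|-2z$. So the value does not fall.

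*Undoing the shortcuts of round $i$.* Treat each edge $uv\in F$ shortened in this stage as a separate parallel edge of length $\sigma(u,v)$. Remove these edges one at a time.

Suppose that removing $uv$ splits the configuration into sides $U_1\ni u$ and $U_2\ni v$. Take the set $K$ attaining $\sigma(u,v)$. Label its clusters by their sides, leaving those outside $U$ free. Some $Q\subseteq K$ meets both sides and satisfies

$$\mathrm{St}_i(Q)-p_i(\text{free clusters in }Q)\le\sigma(u,v).$$

Add to $F$ an optimal tree for $Q$ under $\ell_i$, and add to $U$ all clusters it meets. This restores connectivity. Since prizes are nonnegative, the exchange does not lower the value.

*Reaching state $i$.* Each pending purchase $(i,K,Z)$ with this index $i$ now has credit $-\mathrm{St}_i(K)$. Replace it by an optimal tree for $K$, again adding all clusters met. The value does not fall.

At state 0 nothing is pending. Take a spanning tree of $U$ from $F$ and the zero-length edges. Undoing the initial rounding loses at most $3n$ more. ∎

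## 4. Analysis: proof of Theorem 1

### 4.1 Two lemmas

**Lemma 6.** Let $H$ be a tree. Consider the pairs (step after state $i$, cluster active in that step) in which the cluster contains some but not all vertices of $H$. There are at most $\ell_i(H)+n$ such pairs.

*Proof.* Charge each pair to an edge of $H$ leaving the cluster. Each charge shortens that edge by 1, except possibly one charge in the step where its length reaches 0. ∎

The next lemma is our substitute for the gainless theorem. If no small set of clusters has much more weight than Steiner cost, then the shortcuts let us drop clusters from a tree and save nearly their whole weight. Put $\beta=2\log_2(h+2)+2$.

**Lemma 7 (local to global).** Consider a state with prizes $p$ and Steiner costs $\mathrm{St}$. Let $\mathrm{St}'$ denote Steiner costs after the following shortcut stage. Let $\emptyset\ne\mathcal S'\subseteq\mathcal S$ be sets of clusters, and let $\Delta\ge0$. Suppose that weights $0\le w(X)\le p(X)$ on $\mathcal S$ satisfy

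$$w(K)\le\mathrm{St}(K)+\Delta\qquad\text{for all }K\subseteq\mathcal S\text{ with }|K|\le h. \tag{4}$$

Then

$$\mathrm{St}'(\mathcal S')\ \le\ \mathrm{St}(\mathcal S)-w(\mathcal S)+8\beta\Delta\big(|\mathcal S'|+|\mathcal S|/h\big).$$

*Proof.* By (4), each cluster has weight at most $\Delta$. This settles the case $|\mathcal S|=1$.

Otherwise take an inclusion-minimal optimal tree for $\mathcal S$. For each $X\in\mathcal S$, attach a zero-length pendant copy of one of the tree's vertices in $X$. Split vertices of degree above 3 using zero-length edges. The resulting tree has length $\mathrm{St}(\mathcal S)$, and its leaves, called *terminals*, correspond to $\mathcal S$.

Root it at a terminal of $\mathcal S'$. Apply Lemma 4 with $M_0=\mathcal S'$, unit weights on the terminals, and $B=h$. Then $|M|\le2(|\mathcal S'|+|\mathcal S|/h)$.

For a subtree $H$ of a piece, define

$$\mathrm{ex}(H)=\text{length}(H)-w(\text{unmarked terminals in }H).$$

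By (4), $\mathrm{ex}(H)\ge-\Delta$.

**Claim.** If a piece $H$ has two marked nodes $u,v$, their distance after the shortcut stage is at most $\mathrm{ex}(H)+\beta\Delta$.

This is clear if $u$ and $v$ lie in the same cluster. Otherwise let $K$ consist of the clusters of the at most $h+2$ leaves of $H$, and fix any labelling of $K$. It suffices to bound its net cost. The leaves of $H$ inherit the labels of their clusters.

Let $R$ be the minimal subtree containing the leaves labelled 1 or 2, with its degree-2 nodes suppressed. Its inner nodes have degree 3, so each node is within $\log_2(h+2)$ edges of a leaf. Give each node of $R$ the label of a nearest leaf. Both labels occur, so some edge has differently labelled ends. Hence two differently labelled leaves are joined in $R$ by a path with at most $\beta-2$ inner nodes.

Let $P$ be the corresponding path in $H$. At most $\beta-2$ of the branches hanging from $P$ contain a labelled leaf. Delete these branches, including their attaching edges, to obtain $H'$. Each deleted branch has $\mathrm{ex}\ge-\Delta$, so

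$$\mathrm{ex}(H')\le\mathrm{ex}(H)+(\beta-2)\Delta.$$

The leaves of $H'$ are the two ends of $P$ and some free terminals. Let $Q$ be the set of their clusters. Since $p\ge w$, and each end of $P$ contributes weight at most $\Delta$,

$$\mathrm{St}(Q)-p(\text{free clusters in }Q)\le\mathrm{ex}(H')+2\Delta\le\mathrm{ex}(H)+\beta\Delta.$$

This proves the claim.

The pieces with two marked nodes connect all of $M$, and $\mathrm{ex}(H)+\beta\Delta\ge0$ for every other piece. Therefore

$$\mathrm{St}'(\mathcal S')\le\sum_{\text{pieces }H}\big(\mathrm{ex}(H)+\beta\Delta\big)\le\mathrm{St}(\mathcal S)-w(\mathcal S)+|M|\Delta+3|M|\beta\Delta .$$

The bound on $|M|$ finishes the proof. ∎

### 4.2 Windows and gaps

Let $\nu_j$ count the pairs (step of round $j$, active cluster meeting $T^*$). Active clusters avoid $r$, so Lemma 6 gives $\sum_j\nu_j\le C$.

For an offset $a_0\in\{0,\dots,m-1\}$, put $a_q=a_0+qm$ and $b_q=a_{q+1}-g$. Rounds $a_q,\dots,b_q-1$ form **window $q$**, and rounds $b_q,\dots,a_{q+1}-1$ form **gap $q$**. Let $\gamma_q$ be the sum of $\nu_j$ over gap $q$.

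The algorithm does not depend on the offset, and each round lies in a gap for at most $g$ of the $g^2$ offsets. So we can fix $a_0$ with

$$\sum_q\gamma_q\le C/g. \tag{5}$$

Let $S_0=V(T^*)$. Let $S_{q+1}$ consist of $r$ and those vertices of $S_q$ whose prize is positive at every moment from state $b_q$ through state $a_{q+1}$. Let $\mathcal S_q$ be the set of clusters of state $a_q$ that meet $S_q$, and put $n_q=|\mathcal S_q|-1$.

For $q\ge1$, at least $n_q$ active clusters meet $T^*$ in every step of round $a_q-1$. Hence $\tau_{a_q}n_q\le2\nu_{a_q-1}$. Also $\tau_{a_0}n_0\le hn^2$. By (2),

$$\sum_q\tau_{a_q}n_q\le3C. \tag{6}$$

If $a_q\ge\log_2L$, then (2) and (6) give $n_q\le3<h$. So there is a first index $q^*$ with $n_{q^*}<h$, and $a_{q^*}\le J$.

We track the potential

$$\Phi_q=p_{a_q}(S_q)-\rho\,\mathrm{St}_{a_q}(\mathcal S_q).$$

Fewer than $hn$ steps precede state $a_0$, so

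$$\Phi_0\ge p(T^*)-\rho\,c(T^*)-2hn^2. \tag{7}$$

### 4.3 One window

Fix $q<q^*$, and write $a=a_q$, $b=b_q$, $a'=a_{q+1}$. For $X\in\mathcal S_q$ put

$$w(X)=\tfrac1\rho\max\{0,\ p_a(X\cap S_q)-p_b(X\cap S_q)\}.$$

Clearly $0\le w(X)\le p_a(X)$. We verify (4) at state $a$ with $\Delta=2\tau_b$.

Let $K\subseteq\mathcal S_q$ have at most $h$ clusters. The window has $t=\tau_b-\tau_a\le\tau_b-n$ steps. Suppose the vertices in $\bigcup K$ receive $N$ tokens during the window, of which $N'$ are unredeemed at state $b$.

Apply Lemma 6 to an optimal tree for $K$. In each step at most one cluster contains that whole tree, so

$$N\le\mathrm{St}_a(K)+n+t.$$

The pair $(a,K)$ fails (3) at the end of round $b-1$, so

$$N'\le\big(\mathrm{St}_a(K)+2t\big)/\sqrt2.$$

The net cost of a token to its holder is $\sqrt2$ if it has been redeemed, and 2 otherwise. The only other prize changes are refunds for older tokens and rounding, and both are increases. Therefore

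$$\begin{aligned}\rho\,w(K)&\le\sqrt2\,N+(2-\sqrt2)N'\\&\le(2\sqrt2-1)\,\mathrm{St}_a(K)+\sqrt2\,(n+t)+2(\sqrt2-1)\,t\\&\le\rho\,\big(\mathrm{St}_a(K)+2\tau_b\big).\end{aligned}$$

This proves (4).

Form $\mathcal S'$ by choosing, inside each cluster of $\mathcal S_{q+1}$, one cluster of $\mathcal S_q$. Lengths only decrease, so $\mathrm{St}_{a'}(\mathcal S_{q+1})\le\mathrm{St}'(\mathcal S')$. Since $n_q\ge h$, we have $|\mathcal S'|+|\mathcal S_q|/h\le n_{q+1}+3n_q/h$. Moreover $\tau_b=2^{-g}\tau_{a'}=2^{-g}h\tau_a$. Lemma 7 now gives

$$\mathrm{St}_{a'}(\mathcal S_{q+1})\le\mathrm{St}_a(\mathcal S_q)-w(\mathcal S_q)+16\beta2^{-g}\big(\tau_{a'}n_{q+1}+3\tau_an_q\big). \tag{8}$$

During the gap, the vertices of $T^*$ pay at most $2\gamma_q$ in total. A vertex of $S_q\setminus S_{q+1}$ has prize 0 at some moment of the gap, so it pays at least its prize at state $b$. Hence

$$p_{a'}(S_{q+1})\ge p_b(S_q)-2\gamma_q\ge p_a(S_q)-\rho\,w(\mathcal S_q)-2\gamma_q. \tag{9}$$

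Combining (8) and (9), the terms in $w$ cancel:

$$\Phi_{q+1}\ge\Phi_q-2\gamma_q-16\rho\beta2^{-g}\big(\tau_{a'}n_{q+1}+3\tau_an_q\big).$$

### 4.4 Conclusion

Sum over $q<q^*$. Using (2), (5), (6), (7) and $\beta2^{-g}=O(g^22^{-g})=O(1/g)$, we get

$$\Phi_{q^*}\ge p(T^*)-\rho\,c(T^*)-O(C/g).$$

Since $|\mathcal S_{q^*}|\le h$, the algorithm applies Lemma 5 to $\mathcal S_{q^*}$. It obtains a tree of profit at least $\Phi_{q^*}-O(nJ)$. Finally, $nJ=O(hn^2)=O(C/g)$ and $C\le2c(T^*)$. This proves (1) with $\alpha=\rho+O(1/g)$. ∎

## 5. From LMP to k-MST: proof of Theorem 2

Lagrangian relaxation gives one tree that is too small and one that meets the quota, and the two may be unrelated. We move from one to the other in small steps, completing each intermediate solution with a fixed Goemans–Williamson forest. Then we stop where the size crosses $k$.

Put $\alpha^*=2-\tfrac12(2-\alpha)^2$. Let $1/\varepsilon\ge6$ be an integer, and put $\eta=\varepsilon^2$. We find a feasible tree of cost at most $(\alpha^*+O(\varepsilon))\mathrm{OPT}$.

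### 5.1 Preprocessing

Let $T^*$ be optimal. The case $c(T^*)=0$ is trivial. Otherwise, by trying polynomially many scalings, assume $1/(1+\varepsilon)\le c(T^*)\le1$.

Delete the edges costing more than 1. Subdivide every other edge into $1/\eta$ equal parts, using new vertices of size 0. Pass to the shortest-path metric on the component of $r$.

Let $W\ni r$ be a maximal subset of $V(T^*)$ whose pairwise distances along $T^*$ exceed $\eta$. An Euler tour shows that $|W|\le1+2/\eta$, so we can guess $W$. Delete all vertices farther than $\eta$ from $W$, keeping the other distances. The tree $T^*$ survives. We analyse the correct guesses, and the algorithm returns the cheapest feasible tree over all guesses.

The edges of cost at most $3\eta$ connect $W$, as one sees by following $T^*$. Consequently, a minimum spanning tree on any superset of $W$ has all edges of cost at most $3\eta$.

A **block** is a connected subgraph that meets $W$, together with a *price* $\mathrm{pr}\in(0,2\varepsilon]$ that is at least its length.

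**Lemma 8.** Consider a tree of length $D$ whose edges have length at most $4\eta$. Its vertices can be covered by blocks of total price at most $(1+12\varepsilon)D+12\varepsilon^2$, using only its own vertices and $W$. Any two of these blocks are joined by a chain of blocks in which consecutive ones share a vertex of $W$. The same holds if some tree edges have already been bought and are given length 0.

*Proof.* Split vertices so that all degrees are at most 3, and root the tree. Weight each node by the length of its parent edge. Apply Lemma 4 with $B=\varepsilon$ and $M_0$ consisting of the root. A one-vertex tree counts as one piece.

There are at most $6(1+D/\varepsilon)$ pieces, each of length at most $\varepsilon+4\eta$. For each marked node, fix a nearest vertex of $W$, and add the edge to that vertex to every piece containing the node. Price each resulting block at the length of its piece plus $2\eta$. ∎

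### 5.2 Two trees

For $\lambda\ge0$, run the $\alpha$-LMP algorithm with prizes $\lambda s(v)/(1+12\varepsilon)$, plus a bonus of $3+\lambda s(V)$ on each vertex of $W$. By (1), the output $T$ contains $W$ and satisfies

$$(1+12\varepsilon)c(T)-\lambda\big(s(T)-k\big)\le(1+12\varepsilon)\alpha.$$

If the output for $\lambda=0$ meets the quota, we are done. For $\lambda=7$ it must meet the quota, because sizes are integers and the right side is at most 6.

Bisection gives two multipliers at distance at most $\varepsilon/s(V)$ whose trees satisfy $s(T_1)<k\le s(T_2)$. Let $\lambda$ be the smaller multiplier. Replace each $T_i$ by a minimum spanning tree on its vertices, and let $\mathcal B_i$ be its block family from Lemma 8. We regard the two families as disjoint. Then

$$\mathrm{pr}(\mathcal B_i)-\lambda\big(s(T_i)-k\big)\le\alpha+O(\varepsilon)\qquad(i=1,2). \tag{10}$$

In particular, $\mathrm{pr}(\mathcal B_1)\le\alpha+O(\varepsilon)$.

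### 5.3 One moat system

Run the growth phase of Goemans and Williamson [11] for time $2\eta$, as follows. In this section, *clusters* are the components of a forest $F$, initially empty. A cluster $X$ is *active* if it meets $W$ or if $2\sum_{S\subseteq X}y_S<\lambda s(X)$. Each active cluster raises its variable $y_X$ at unit rate. An edge $e$ between different clusters enters $F$ when $\sum_{S:e\in\delta(S)}y_S=c_e$.

A **dead set** is a cluster that is inactive at some time. The clusters form a laminar family, and the following hold.

- **(G1)** For every edge, $\sum_{S:e\in\delta(S)}y_S\le c_e$, with equality on $F$. So edges of $F$ cost at most $4\eta$.
- **(G2)** For $A\subseteq V\setminus W$, we have $2\sum_{S\subseteq A}y_S\le\lambda s(A)$, with equality if $A$ is a union of dead sets.
- **(G3)** At the end, $W$ lies in one cluster and all other clusters are dead.

Property (G2) follows by summing over the maximal clusters inside $A$. For (G3), every active cluster contains a vertex that has been active throughout. By time $2\eta$, any two such vertices at distance at most $3\eta$ lie in the same cluster.

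For a block family $\mathcal B$, merge the clusters active at time $t$ whenever they meet a common block. Let $\kappa_t(\mathcal B)$ be the number of resulting classes. Define

$$f(\mathcal B)=2\int_0^{2\eta}\big(\kappa_t(\mathcal B)-1\big)\,dt,\qquad G(\mathcal B)=\mathrm{pr}(\mathcal B)+f(\mathcal B)-\lambda\big(s(V)-k\big).$$

The function $f$ is nonincreasing. It is also supermodular, because the number of classes that a given block meets can only fall as other blocks are added.

Every set that meets $T^*$ and avoids $r$ is crossed by an edge of $T^*$. So (G1) and (G2) give

$$f(\emptyset)=2\sum_{S\not\ni r}y_S\le2c(T^*)+\lambda s(V\setminus T^*).$$

Vertices of $W$ are always active, so $\mathcal B_i$ merges all active clusters that meet $T_i$. Thus $f(\mathcal B_i)\le\lambda s(V\setminus T_i)$ by (G2). Together with (10), these bounds give

$$G(\emptyset)\le2,\qquad G(\mathcal B_i)\le\alpha+O(\varepsilon). \tag{11}$$

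**Lemma 9.** One can compute a sequence of block families that starts at $\mathcal B_1$ and ends at a superset of $\mathcal B_2$, such that consecutive families differ by one block and every family has $G\le\alpha^*+O(\varepsilon)$.

*Proof.* Given disjoint families $\mathcal A$ and $\mathcal B$, add the blocks of $\mathcal B$ to $\mathcal A$ greedily, by largest decrease of $f$ per unit price. By supermodularity these ratios are nonincreasing. So each prefix $\mathcal B'$, with $x=\mathrm{pr}(\mathcal B')/\mathrm{pr}(\mathcal B)$, satisfies

$$G(\mathcal A\cup\mathcal B')\le(1-x)\,G(\mathcal A)+x\,G(\mathcal A\cup\mathcal B). \tag{12}$$

Order $\mathcal B_1$ greedily, starting from the empty family. Let $\mathcal A$ be the shortest prefix whose price fraction is at least $x_0=(2-\alpha)/2$. By (11) and (12), this prefix and all longer ones have

$$G\le2-x_0(2-\alpha)+O(\varepsilon)=\alpha^*+O(\varepsilon).$$

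Remove blocks in reverse order until $\mathcal A$ remains. Then add $\mathcal B_2$ greedily. Since $f$ is nonincreasing and $\mathrm{pr}(\mathcal A)\le x_0\,\mathrm{pr}(\mathcal B_1)+2\varepsilon$,

$$G(\mathcal A\cup\mathcal B_2)\le G(\mathcal B_2)+\mathrm{pr}(\mathcal A)\le\alpha+x_0\alpha+O(\varepsilon)=\alpha^*+O(\varepsilon).$$

Inequality (12) bounds the families in between. ∎

### 5.4 Completing a family

Represent each block by **links**: auxiliary edges from one of its vertices in $W$ to each of its other vertices. Buying the block connects the ends of all its links.

For a link set $\Lambda$, scan $F$ in order of insertion. Keep an edge unless its ends are already connected by $\Lambda$ and the edges kept earlier. Call the result $F(\Lambda)$. Note that $\Lambda\subseteq\Lambda'$ implies $F(\Lambda')\subseteq F(\Lambda)$.

For $\Lambda\subseteq\Lambda'$, define $H(\Lambda,\Lambda')$ by pruning the graph $(V,F(\Lambda)\cup\Lambda')$. While some dead set meets the current graph, contains no end of a link, and has at most one edge leaving it, delete its vertices.

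**Lemma 10.** Suppose $\Lambda$ contains all links of a family $\mathcal B$, and $\Lambda'\supseteq\Lambda$ has at most one more link. Then $H=H(\Lambda,\Lambda')$ is connected, contains $W$ and $\Lambda'$, and contains both $H(\Lambda,\Lambda)$ and $H(\Lambda',\Lambda')$. Moreover,

$$c(H\cap F)+\lambda s(V\setminus H)\le f(\mathcal B)+4\eta.$$

*Proof.* Before pruning, the graph has the same components as $F\cup\Lambda'$. By (G3), each component that avoids $W$ is a dead set without links, so it is deleted. No deletion removes a vertex of $W$ or an end of a link. Deleting a set with at most one leaving edge keeps the rest of the component of $W$ connected.

For the containments, let $H'$ be $H(\Lambda,\Lambda)$ or $H(\Lambda',\Lambda')$. Initially it is a subgraph of the graph being pruned to $H$. While this holds, a set deleted from that graph has at most one leaving edge in $H'$ and no end of a link. Since $H'$ is fully pruned, the set is disjoint from $H'$. By induction, $H'\subseteq H$.

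For the cost, fix a time $t$ and merge its clusters along $\Lambda$ into *parts*. Call a part active if it contains an active cluster. There are at most $\kappa_t(\mathcal B)$ active parts. Every link has an end in $W$, so an inactive part is a single dead set containing no end of a link in $\Lambda$.

By the construction of $F(\Lambda)$, the edges of $H\cap F$ between different clusters form a forest on the parts that meet $H$. Each inactive part in this forest has degree at least 2, except possibly one containing an end of the extra link. So the active parts meeting $H$ have total degree at most twice their number.

An active cluster disjoint from $H$ has no links and is a part by itself. Hence

$$\sum_{X\text{ active}}|\delta(X)\cap H\cap F|+2\cdot\#\{X\text{ active}:X\cap H=\emptyset\}\le2\kappa_t(\mathcal B).$$

Integrate over $t$. The first term gives $c(H\cap F)$ by (G1). The second gives $\lambda s(V\setminus H)$ by (G2), since $V\setminus H$ is a union of dead sets. The right side gives $f(\mathcal B)+4\eta$. ∎

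### 5.5 Meeting the quota

For two consecutive families in Lemma 9, pass from the smaller link set to the larger one link at a time, say $\Lambda_0\subset\Lambda_1\subset\cdots$. Lemma 10 gives

$$H(\Lambda_0,\Lambda_0)\subseteq H(\Lambda_0,\Lambda_1)\supseteq H(\Lambda_1,\Lambda_1)\subseteq\cdots .$$

Concatenate these sequences, reversing those in which a block is removed. At the front, put the connected graph on $V(T_1)$ formed by the links of $\mathcal B_1$.

Consecutive graphs are nested. The first has size below $k$, and the last contains $V(T_2)$. So some consecutive pair satisfies $H\subseteq H'$ and $s(H)<k\le s(H')$.

Let $\mathcal B$ be the larger of the two families associated with this pair, or $\mathcal B_1$ if it is the first pair. Then $\mathcal B$ supplies all links of $H'$. By (10), Lemmas 9 and 10, and the price bound $2\varepsilon$ for one block,

$$\mathrm{pr}(\mathcal B)+c(Y\cap F)-\lambda\big(s(Y)-k\big)\le\alpha^*+O(\varepsilon)\qquad\text{for }Y\in\{H,H'\}.$$

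Put

$$\mu=\frac{k-s(H)}{s(H')-s(H)},\qquad D=c(H'\cap F)-c(H\cap F).$$

Averaging the two inequalities with weights $1-\mu$ and $\mu$ cancels $\lambda$:

$$\mathrm{pr}(\mathcal B)+c(H\cap F)+\mu D\le\alpha^*+O(\varepsilon). \tag{13}$$

Buy $\mathcal B$ and $H\cap F$. This connects $V(H)$, which contains $W$. Give length 0 to the links and to $H\cap F$. A spanning tree of $H'$ then has length at most $D$, and its edges have length at most $4\eta$. Cover it by blocks using Lemma 8, and assign each vertex of $H'\setminus H$ to one block containing it.

Buy these blocks in decreasing order of assigned size per unit price, until the assigned size reaches $k-s(H)$. Before the last block, we have collected less than a $\mu$ fraction of the assigned size, and so have paid at most a $\mu$ fraction of the total price. The additional cost is therefore at most

$$\mu\big((1+12\varepsilon)D+12\varepsilon^2\big)+2\varepsilon.$$

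Every block meets $W$, so the bought graph is connected, and it has size at least $k$. By (13), its cost is at most $\alpha^*+O(\varepsilon)$. Map it back to the input graph and take a spanning tree. Since $\mathrm{OPT}\ge1/(1+\varepsilon)$, this proves the reduction.

Finally, $2-\tfrac12(2-\rho)^2=6\sqrt2-\tfrac{13}2$, so Theorem 1 gives the stated ratio for k-MST. ∎

## 6. PCST: proof of Theorem 3

Let an optimal tree $T^*$ have edge cost $c^*$ and penalty $\pi^*$. Theorem 1 with $p=\pi$ gives a solution of objective value at most

$$(\rho+\varepsilon)c^*+\pi^*. \tag{14}$$

We construct a second solution by threshold rounding. Put $d=2^{\lceil1/\varepsilon\rceil}$. For $U\ni r$ and $y\in[0,1]^V$, let $\Gamma_U(y)$ be the value of the following LP. It has a variable $x_{K,i}\ge0$ for each $K\subseteq U$ with $|K|\le d$ and each $i\in K$. Here $\mathrm{St}(K)$ is the Steiner cost of $K$ in the input graph.

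$$\min\sum_{K,i}\mathrm{St}(K)\,x_{K,i}\qquad\text{s.t.}\quad\sum_{K\cap S\ne\emptyset,\ i\notin S}x_{K,i}\ge y_v\quad\text{for all }v\in S\subseteq U\setminus\{r\}.$$

Minimum-cut separation solves this LP in polynomial time. For $y=\mathbf 1$ it is the directed hypergraphic relaxation with terminal set $U$. (Adding a zero-distance Steiner copy of each vertex makes all components full.) We use two published results.

- **Borchers and Du [5].** Every Steiner tree can be replaced by a hypertree of components with at most $d$ terminals each, at a cost increase of a factor at most $1+1/\lfloor\log_2d\rfloor$. Applied to the terminals $U\cap V(T^*)$, this gives $\Gamma_U(\mathbf 1_{V(T^*)})\le(1+\varepsilon)c^*$ for every $U$.
- **Goemans, Olver, Rothvoß and Zenklusen [10]**, building on [6]. One can deterministically compute a Steiner tree for $U$ of cost at most $(\ln4+\varepsilon)\Gamma_U(\mathbf 1)$. They use the undirected relaxation, which has the same value as the directed one [7, 13].

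Guess $C_0\in[(1+\varepsilon)c^*,(1+\varepsilon)^2c^*]$ and $P_0\in[\pi^*,(1+\varepsilon)\pi^*]$. Consider the set of $y\in[0,1]^V$ with

$$y_r=1,\qquad\sum_v\pi_v(1-y_v)\le P_0,\qquad\Gamma_U(y)\le C_0\ \text{ for all }U\ni r.$$

By LP duality, this is a polytope whose inequalities have polynomial encoding length. It contains $\mathbf 1_{V(T^*)}$.

Run the ellipsoid method on it, but test the last constraint only on the at most $n$ level sets $U_t=\{v:y_v\ge t\}$ of the current point. A failed test yields a valid separating inequality from the LP dual. Since the polytope is nonempty, the method reaches in polynomial time a point $y$ that passes all its tests.

Scaling an LP solution by $1/t$ shows that $\Gamma_{U_t}(\mathbf 1)\le C_0/t$. Choose $t$ uniformly from $[3/4,1]$ and build a Steiner tree for $U_t$. We have $\mathbb E[1/t]=4\ln(4/3)$ and $\Pr[v\notin U_t]\le4(1-y_v)$. Since $4\ln(4/3)\ln4<1.5953$, the best level set gives objective value at most

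$$(1+O(\varepsilon))\,(1.5953\,c^*+4\pi^*). \tag{15}$$

Average (14) and (15) with weights $0.744$ and $0.256$. The better of the two solutions has value at most $(1+O(\varepsilon))(1.7688\,c^*+1.768\,\pi^*)$. For small enough $\varepsilon$, this is at most $1.769\,(c^*+\pi^*)$. ∎

## References

1. A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade, M. Mahdavi. Prize-collecting Steiner tree: a 1.79 approximation. STOC 2024; arXiv:2405.03792.
2. A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade, M. Mahdavi. Breaking a long-standing barrier: 2−ε approximation for Steiner forest. FOCS 2025.
3. A. Archer, M. Bateni, M. Hajiaghayi, H. Karloff. Improved approximation algorithms for prize-collecting Steiner tree and TSP. SIAM J. Comput. 40, 2011.
4. S. Arora, G. Karakostas. A 2+ε approximation algorithm for the k-MST problem. Math. Program. 107, 2006.
5. A. Borchers, D.-Z. Du. The k-Steiner ratio in graphs. SIAM J. Comput. 26, 1997.
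6. J. Byrka, F. Grandoni, T. Rothvoß, L. Sanità. Steiner tree approximation via iterative randomized rounding. J. ACM 60, 2013.
7. D. Chakrabarty, J. Könemann, D. Pritchard. Hypergraphic LP relaxations for Steiner trees. arXiv:0910.0281.
8. N. Garg. Saving an epsilon: a 2-approximation for the k-MST problem in graphs. STOC 2005.
9. M. X. Goemans. Combining approximation algorithms for the prize-collecting TSP. arXiv:0910.0553.
10. M. X. Goemans, N. Olver, T. Rothvoß, R. Zenklusen. Matroids and integrality gaps for hypergraphic Steiner tree relaxations. STOC 2012; arXiv:1111.7280.
11. M. X. Goemans, D. P. Williamson. A general approximation technique for constrained forest problems. SIAM J. Comput. 24, 1995.
12. A. Gupta, V. Traub. Steiner forest: a simplified better-than-2 approximation. arXiv:2511.18460.
13. T. Polzin, S. Vahdati Daneshmand. On Steiner trees and minimum spanning trees in hypergraphs. Oper. Res. Lett. 31, 2003.
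14. E. Uchoa. Reduction tests for the prize-collecting Steiner problem. Oper. Res. Lett. 34, 2006.
15. Cost-utility trade-off in multi-vehicle routing: an approximation algorithm for k-penalized multi-depot multiple TSP. arXiv:2612.09723.
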